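\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\title{Symmetric differentials on surfaces\\ with infinite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\text{\bf Z}}
\def\Q{\text{\bf Q}}
\def\R{\text{\bf R}}
\def\P{\text{\bf P}}
\def\arrow{\rightarrow}
\def\X{\widetilde{X}}
\def\dbar{\overline{\partial}}
\def\vol{\text{\rm vol}}
\def\Ric{\text{\rm Ric}}
\def\dist{\text{\rm dist}}
\def\J{\mathcal{J}}
\def\E{\mathcal{E}}
\def\ida{\mathfrak{a}}
\def\idb{\mathfrak{b}}

\begin{document}
\maketitle
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

A symmetric differential on a complex manifold $X$ is a holomorphic
section of $S^m\Omega^1_X$ for some $m>0$. Esnault's question is whether
an infinite fundamental group forces a smooth complex projective variety
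to carry a nonzero one. Brunebarbe, Klingler, and Totaro showed that it
does, for compact K\"ahler manifolds as well, provided that $\pi_1X$ has
a finite-dimensional representation with infinite image over some field
\cite{BKT}. That hypothesis is now known to be a real restriction, even
in dimension 2. Hu and Wu have constructed projective surfaces whose
fundamental group is infinite and has no nontrivial finite-dimensional
representation \cite{HW}.

Here we remove the linearity hypothesis for surfaces, apart from one
class of surfaces which lies on a single line in the plane of Chern
numbers.

\begin{theorem}
\label{main}
Let $X$ be a compact K\"ahler surface with infinite fundamental group.
Then $X$ has a nonzero symmetric differential, except possibly when $X$
is of general type and its minimal model has nef cotangent bundle and
satisfies $c_1^2=c_2$.
\end{theorem}

The proof usually produces as many symmetric differentials as a surface
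can have. Recall that the cotangent bundle of a surface $X$ is {\it big}
if $h^0(X,S^m\Omega^1_X)$ grows like $m^3$.

\begin{theorem}
\label{big}
Let $X$ be a minimal surface of general type whose fundamental group is
not virtually nilpotent. Then either $\Omega^1_X$ is big, or
$\Omega^1_X$ is nef and $c_1^2(X)=c_2(X)$.
\end{theorem}

\begin{remark}
(1) The theorem of \cite{BKT} builds on work of Arapura \cite{Arapura}
and Klingler \cite{Klingler}. It was extended to quasi-projective
varieties by Brotbek, Daskalopoulos, Deng, and Mese \cite{BDDM}; see
\cite{Deng} for a survey. All of these arguments start from the harmonic
map associated to a linear representation. Brunebarbe and Campana need
no representation \cite{BC}, but they obtain a section of
$S^m\Omega^p_X$ for some $p\geq 1$, which every variety of general type
has anyway.

(2) For $c_1^2>c_2$, Bogomolov proved that a surface of general type has
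big cotangent bundle, whatever its fundamental group \cite{Bogomolov}.
So our results concern the range $c_1^2\leq c_2$. There Riemann-Roch
gives nothing, and many surfaces of general type, such as the smooth
surfaces of degree at least 5 in $\P^3$, have no symmetric differentials
\cite{Sakai}.

The closest precursor of Theorem \ref{big} is Sakai's criterion: a
surface of general type which maps onto a curve of genus at least 2 has
big cotangent bundle \cite{Sakai}. Brotbek, de Oliveira, and Rousseau
extended this to fibrations over orbifold curves of general type
\cite{BOR}. Bigness was also known for the base of a variation of Hodge
structure with generically immersive period map \cite{BKT}.

(3) Our starting point is the method of Napier and Ramachandran
\cite{NR}, who reproved and extended Nori's weak Lefschetz theorem by
restricting $L^2$ sections on a covering space to the formal
neighborhood of a compact subvariety. We apply it to the diagonal
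$\Delta$ in the covering $Z=(\X\times\X)/\pi_1X$ of $X\times X$. This
gives sections of $S^m\Omega^1_X$ twisted by a fixed ample line bundle,
for infinitely many $m$. The problem is to remove the twist.

We count the linear conditions for an $L^2$ section to vanish to order
$m$ along $\Delta$. Suppose that $\X$ is not covered by compact curves
and that $\Omega^1_X$ is not big. If there are only $O(m^2)$ conditions,
then $\pi_1X$ is exhausted by sets of bounded doubling, and so it is
virtually nilpotent by Breuillard, Green, and Tao (Theorem \ref{slow}).
That happens as soon as another compact surface in $Z$ meets $\Delta$ in
a curve which is not numerically negligible (Theorem \ref{junction}).
Otherwise we get a lower bound for the number of twisted symmetric
differentials (Theorem \ref{lower}). The bound is sharp enough to force
$\Omega^1_X$ to be nef.

(4) We do not answer Esnault's question in dimension greater than 2, nor
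for the exceptional surfaces in Theorem \ref{main}. For those surfaces
our upper bound on the number of conditions has order $m^3$, which is
too large for Theorem \ref{slow}. Exceptional surfaces do exist, for
example smooth ample divisors in abelian threefolds, but we know none
whose fundamental group is not virtually nilpotent. Combining Theorem
\ref{main} with \cite{BKT}, a minimal counterexample of dimension 2 would
have nef cotangent bundle, $c_1^2=c_2>0$, and no linear representation
with infinite image.
\end{remark}

\vspace{0.2cm}
Convention: For a surface $X$, we write $K$ for the canonical class,
$\pi:P\arrow X$ for the bundle of hyperplanes in $\Omega^1_X$, and $\xi$
for the class of $O(1)$ on $P$. Divisors on $X$ are pulled back to $P$
without change of notation, so that
$H^0(P,m\xi+B)=H^0(X,S^m\Omega^1_X\otimes B)$. The bundle $\Omega^1_X$
is called nef or big when $\xi$ is. We have $\xi^3=c_1^2(X)-c_2(X)$.

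\section{Square-integrable sections on coverings}
\label{setup}

Let $Y\arrow M$ be a connected covering of a smooth complex projective
variety. Fix a K\"ahler form $\omega$ on $M$ and a hermitian line bundle
$L$ on $M$, and pull both back to $Y$. The curvature form of $L$ is
$\Theta_L=-i\partial\dbar\log|e|^2$, for a local holomorphic frame $e$.
Let $H(Y,L)$ be the Hilbert space of $L^2$ holomorphic sections of $L$
on $Y$. As a vector space it does not depend on the metrics. For a closed
subspace $W$ with orthonormal basis $(F_i)$, the {\it Bergman function} is
$$B_W(p)=\sum_i|F_i(p)|^2=\sup\{|F(p)|^2: F\in W,\ \|F\|\leq 1\}.$$
Its integral over $Y$ is $\dim W$. For a quasi-plurisubharmonic function
$\psi$, let $\J(\psi)$ be the multiplier ideal, which consists of the
holomorphic germs $f$ with $|f|^2e^{-\psi}$ locally integrable. We use
the following standard facts.

\begin{lemma}
\label{l2}
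(1) The function $B_W$ and its first two derivatives are bounded on $Y$,
and $B_W(p)$ is at most a constant times the integral of $B_W$ over the
unit ball around $p$. The constants do not depend on $W$ or $p$. If
$W\neq 0$, then $i\partial\dbar\log B_W\geq-\Theta_L$.

(2) Let $\psi$ be a quasi-plurisubharmonic function on $Y$ with
$\Theta_L+\Ric(\omega)+i\partial\dbar\psi\geq\kappa\omega$, where
$\kappa>0$. Every $\dbar$-closed $L$-valued $(0,1)$-form $v$ with
$\int|v|^2e^{-\psi}<\infty$ can be written as $\dbar u$ with
$\int|u|^2e^{-\psi}\leq\kappa^{-1}\int|v|^2e^{-\psi}$.

(3) Suppose in addition that $\psi$ is bounded above, and bounded below
outside a compact set. Then $H(Y,L)\arrow H^0(Y,L\otimes O_Y/\J(\psi))$
is surjective.

(4) If $L$ is a sufficiently high power of an ample line bundle, then
$B_{H(Y,L)}$ is bounded below by a positive constant.

(5) Let $D\subset M$ be a smooth connected divisor, with inverse image
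$Y_D\subset Y$. If $L-K_M-D$ is ample, then $H(Y,L)\arrow H(Y_D,L)$ is
surjective.
\end{lemma}

\begin{proof}
Part (1) follows from the mean value inequality and the Cauchy estimates
on the lifts of finitely many coordinate balls in $M$. Part (2) is the
H\"ormander-Demailly estimate on a complete K\"ahler manifold
\cite[Th\'eor\`eme 5.1]{Demailly}. For (3), patch local holomorphic
lifts of a given section of $L\otimes O_Y/\J(\psi)$ into a smooth
section $s$ with compact support. Solve $\dbar u=\dbar s$ by (2); then
$s-u$ is the required lift. The same construction, with a weight having
a logarithmic pole at one point, proves (4). The constants are uniform
because $M$ is compact. Part (5) is the Ohsawa-Takegoshi-Manivel
extension theorem \cite{DemaillyOT}. We apply it on the Stein manifold
obtained from $Y$ by removing the inverse image of a general hyperplane
section of $M$, and use that $L^2$ holomorphic sections extend across
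divisors.
\end{proof}

From here through section \ref{curves}, $X$ is a smooth projective
surface with infinite fundamental group $G$ and universal cover $\X$. Let
$$Z=(\X\times\X)/G,$$
where $G$ acts diagonally. This is an infinite covering of $X\times X$.
The two projections $p_1,p_2:Z\arrow X$ have fibers isomorphic to $\X$.
The diagonal of $\X\times\X$ gives a compact submanifold $\Delta\cong X$
of $Z$, whose ideal sheaf $I$ satisfies $I^m/I^{m+1}=S^m\Omega^1_X$.

Fix an ample line bundle $A$ on $X$, with a metric whose curvature
$\omega$ is positive, and put $V=H(Z,A\boxtimes A)$. After replacing $A$
by a power, we can assume that $A-K$ is ample and that the Bergman
functions of $H(\X,A)$, $H(\X,A^2)$, and $V$ are at least $2c_0$, for
some $c_0>0$. Let $V^m\subset V$ be the subspace of sections which
vanish to order at least $m$ along $\Delta$. Taking the leading term
gives an injection
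$$V^m/V^{m+1}\hookrightarrow H^0(X,S^m\Omega^1_X\otimes A^2).$$
So the number
$$r(m)=\dim V/V^m$$
is finite.

We note two consequences. First, $V$ has infinite dimension, since $Z$
has infinite volume, and $\cap_mV^m=0$. So
$H^0(X,S^m\Omega^1_X\otimes A^2)\neq 0$ for infinitely many $m$, and
hence $\xi$ is pseudoeffective. This is the argument of \cite{NR}.
Second, $B_V-B_{V^m}$ is the Bergman function of the finite-dimensional
space $(V^m)^{\perp}$, and so it tends to zero at infinity. Therefore
$B_{V^m}\geq c_0$ outside a compact subset of $Z$.

\section{Slow growth along the diagonal}

We say that $\pi_1X$ is {\it generically large} if some point of $\X$
lies on no compact curve in $\X$.

\begin{theorem}
\label{slow}
Suppose that $G=\pi_1X$ is generically large and that $r(m)=O(m^2)$.
Then $G$ is virtually nilpotent.
\end{theorem}

We use the following theorem of Breuillard, Green, and Tao
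\cite[Corollary 1.7]{BGT}. For each $c\geq 1$ there is an $N$ with this
property: if $S$ and $T$ are nonempty finite subsets of a group with
$|ST|\leq c|S|^{1/2}|T|^{1/2}$, then $S$ is covered by $N$ right cosets
of a virtually nilpotent subgroup.

\begin{proof} (Theorem \ref{slow})
Let $o\in\X$ be a point which lies on no compact curve. Put
$H=H(\X,A^2)$, let $H^m\subset H$ be the subspace of sections vanishing
to order at least $m$ at $o$, and write $b_m=B_{H^m}$. In this proof,
all constants are positive and independent of $m$.

The first step is a Hilbert space version of the product property of
pluricomplex Green functions.

\begin{lemma}
\label{product}
For all $x,y\in\X$, we have $B_{V^{2m}}(x,y)\leq c_1(b_m(x)+b_m(y))$.
\end{lemma}

\begin{proof}
Let $F\in V^{2m}$ have norm 1. Its pullback to $\X\times\X$ is bounded
by a constant and vanishes to order at least $2m$ at $(o,o)$. Choose unit
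vectors $e,e'\in H(\X,A)$ with $|e(x)|^2\geq c_0$ and
$|e'(y)|^2\geq c_0$. Then $\Phi=F\cdot(e\boxtimes e')$ is an element of
bounded norm in $H(\X\times\X,A^2\boxtimes A^2)$, which is the Hilbert
tensor product $H\otimes H$.

Write $H=H^m\oplus Q$ as an orthogonal sum. The space $Q$ injects into
the jets of order less than $m$ at $o$. So the component of $\Phi$ in
$Q\otimes Q$ is determined by the Taylor coefficients of $\Phi$ at
$(o,o)$ of degree less than $m$ in each of the two factors. These all
vanish. Thus $\Phi$ lies in $(H^m\otimes H)\oplus(Q\otimes H^m)$, and so
$$c_0^2|F(x,y)|^2\leq|\Phi(x,y)|^2\leq
\|\Phi\|^2\big(b_m(x)b_0(y)+b_0(x)b_m(y)\big).$$
Since $b_0$ is bounded, the lemma follows.
\end{proof}

Put $\epsilon=c_0/(2c_1)$ and $U_m=\{x\in\X: b_m(x)<\epsilon\}$. Choose
a relatively compact open neighborhood $D$ of $o$ with $GD=\X$, and let
$$S_m=\{g\in G: gD\cap U_m\neq\emptyset\}.$$
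Write $Z_g$ for the image of $D\times gD$ in $Z$. If $g\in S_m^{-1}S_m$,
then $Z_g$ meets the image of $U_m\times U_m$. By Lemma \ref{product},
$Z_g$ then contains a point where $B_V-B_{V^{2m}}\geq c_0$. By Lemma
\ref{l2}(1), the integral of $B_V-B_{V^{2m}}$ over the 1-neighborhood of
$Z_g$ is at least a constant. These neighborhoods cover $Z$ with bounded
multiplicity, and the integral over all of $Z$ is $r(2m)$. Therefore
\begin{equation}
\label{doubling}
|S_m^{-1}S_m|\leq c_2\,r(2m).
\end{equation}
In particular, $S_m$ is finite and $U_m$ is relatively compact.

Next we bound $S_m$ from below. The proof combines two known ideas: the
generation of jets on coverings with few compact subvarieties
\cite{Kollar, Takayama}, and the localization of Bergman functions by
$L^2$ estimates, as in \cite{Berman}.

\begin{lemma}
\label{size}
We have $|S_m|\geq c_3m(m-1)$.
\end{lemma}

\begin{proof}
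Let $m\geq 2$. Choose a smooth function $f:(0,\infty)\arrow(-\infty,0]$
with $f(s)=\log(s/\epsilon)$ for $s\leq\epsilon/2$ and $f(s)=0$ for
$s\geq\epsilon$. The function $\psi=f(b_m)$ is nonpositive and vanishes
outside $U_m$. By Lemma \ref{l2}(1), $i\partial\dbar\psi$ is at least a
fixed negative multiple of $\omega$. So for any given $\kappa$, there is
a $k$ independent of $m$ such that Lemma \ref{l2}(2) applies to $L=A^k$
and $\psi$.

Let $W\subset H(\X,A^k)$ be the closed subspace of sections of
$A^k\otimes\J(\psi)$. The zero set of $b_m$ is a compact analytic subset
of $\X$. By the choice of $o$, it has $o$ as an isolated point. Near $o$
we have $\psi\leq m\log\dist(\cdot,o)^2+O(1)$, and so the germs in
$\J(\psi)$ vanish to order at least $m-1$ at $o$. By Lemma \ref{l2}(3),
$$\dim W^{\perp}\geq m(m-1)/2.$$

Let $\chi=\min(1,\dist(\cdot,U_m))$, and let $F\in W^{\perp}$. The form
$F\,\dbar\chi$ vanishes on $U_m$, and $\psi=0$ elsewhere. Taking
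$\kappa$ large enough, we can solve $\dbar u=F\,\dbar\chi$ with
$$\|u\|^2\leq\int|u|^2e^{-\psi}\leq\|F\|^2/4.$$
Then $\chi F-u$ lies in $W$ and is therefore orthogonal to $F$. This
gives $\int\chi|F|^2=\langle u,F\rangle\leq\|F\|^2/2$. So at least half
of the integral of $|F|^2$ comes from the 1-neighborhood $U_m^+$ of
$U_m$. Summing over an orthonormal basis of $W^{\perp}$, we get
$$m(m-1)/4\leq\int_{U_m^+}B_{H(\X,A^k)}.$$
The right side is at most a constant times $|S_m|$.
\end{proof}

By (\ref{doubling}), Lemma \ref{size}, and the assumption on $r(m)$, the
ratio $|S_m^{-1}S_m|/|S_m|$ is bounded. So each set $S_m^{-1}$ is
covered by $N$ right cosets of a virtually nilpotent subgroup $G_m$,
with $N$ independent of $m$. Since $\cap_mH^m=0$, the functions $b_m$
decrease to zero pointwise, and so the sets $S_m$ increase to $G$. Fix
finitely many generators of $G$, and take $m$ so large that $S_m^{-1}$
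contains all words of length at most $N$. If $G_m$ had index greater
than $N$, these words would meet at least $N+1$ right cosets, because
the coset graph is connected. So $G_m$ has finite index in $G$.
\end{proof}

\section{Compact surfaces which meet the diagonal}

We call an irreducible curve $R\subset X\cong\Delta$ a {\it junction
curve} if it is contained in a compact irreducible analytic subset
$T\neq\Delta$ of $Z$ of dimension at least 2. For example, let $X$ be a
double cover of an abelian surface, branched along a smooth ample curve.
The graph of the covering involution lifts to $Z$, and so the
ramification curve is a junction curve.

We call $\alpha\in N^1(X)_{\R}$ a {\it supporting class} if
$\alpha\cdot B\geq 0$ for every line bundle $B$ such that
$H^0(X,S^m\Omega^1_X\otimes B)\neq 0$ for some $m\geq 0$. Taking $m=0$
shows that a supporting class is nef.

\begin{theorem}
\label{junction}
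Suppose that $\pi_1X$ is generically large. If $\alpha\cdot R>0$ for
some supporting class $\alpha$ and some junction curve $R$, then
$\pi_1X$ is virtually nilpotent.
\end{theorem}

We first describe the compact subvarieties of $Z$.

\begin{lemma}
\label{types}
Suppose that $\pi_1X$ is generically large. Let $T\subset Z$ be a
compact irreducible analytic subset of dimension at least 2. Then $T$ is
a surface. Either both projections $T\arrow X$ are generically finite,
or $p_1(T)$ is the image of a compact irreducible curve in $\X$.
\end{lemma}

\begin{proof}
Suppose that $p_2|_T$ is not generically finite. Then every point of $T$
lies on a compact curve in a fiber of $p_2$. So every point of $\X$ over
$p_1(T)$ lies on a compact curve, and hence $p_1(T)\neq X$. In
particular $p_1|_T$ is not generically finite. The same argument applies
with $p_1$ and $p_2$ exchanged. Thus, if either projection fails to be
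generically finite, both $p_1(T)$ and $p_2(T)$ are curves and $T$ is a
surface. In that case, any irreducible curve in a fiber of $p_2|_T$ is a
compact curve in $\X$ which maps onto $p_1(T)$.
\end{proof}

\begin{proof} (Theorem \ref{junction})
By Theorem \ref{slow}, it suffices to show that $\dim V^m/V^{m+1}=O(m)$.
Let $F\in V$ vanish to order exactly $m$ along $\Delta$, with leading
term $F_m\in H^0(X,S^m\Omega^1_X\otimes A^2)$. In local coordinates,
$$F(y+v,y)=F_m(y;v)+O(|v|^{m+1}).$$
Let $j$ be the order of vanishing of $F_m$ along $R$. Since $\alpha$ is
a supporting class, $\alpha\cdot(2A-jR)\geq 0$. So $j\leq j_0$, for an
integer $j_0$ independent of $F$ and $m$. Dividing $F_m$ by the $j$th
power of the equation of $R$ and restricting to $R$ gives a nonzero
section
$$\overline{F}\in H^0(R,S^m\Omega^1_X\otimes A^2(-jR)).$$

We claim that there are a smooth projective curve $R'$, a finite
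surjection $\nu:R'\arrow R$, a line subbundle
$\Lambda\subset\nu^*\Omega^1_X$, and an integer $c$, all independent of
$F$ and $m$, such that $\nu^*\overline{F}$ is divisible by
$\Lambda^{m-c}$ whenever $m\geq c$. Given the claim, filtering
$V^m/V^{m+1}$ by the order of vanishing along $R$ yields
$$\dim V^m/V^{m+1}\leq\sum_{j=0}^{j_0}h^0\big(R',\Lambda^{m-c}\otimes
\nu^*(S^c\Omega^1_X\otimes A^2(-jR))\big)=O(m),$$
which proves the theorem. It suffices to check the divisibility at a
general point of $R'$. Let $T\neq\Delta$ be a compact surface in $Z$
containing $R$. We treat the two cases of Lemma \ref{types} separately.

\smallskip
{\it Case 1: Both projections of $T$ are generically finite.} Let
$T'\arrow T$ be a resolution of singularities on which $I$ becomes the
ideal of a divisor with smooth components. Let $R'$ be a component which
maps onto $R$. Near a general point of $R$, use coordinates $(z,w)$ on
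$X$ with $R=\{z=0\}$. On a small disc $\tau\mapsto(x(\tau),y(\tau))$ in
$T'$ transverse to $R'$ at a general point, we have
$$x(\tau)-y(\tau)=\tau^{\mu}u(\tau),\qquad
z(y(\tau))=\tau^e\cdot(\text{unit}).$$
Here $u(0)\neq 0$, and the integers $\mu,e\geq 1$ depend only on $R'$.
Let $\Lambda$ be the kernel of the natural surjection from
$\nu^*\Omega^1_X=\nu^*(I/I^2)$ to the line bundle
$(I\cdot O_{T'})|_{R'}$. Its fiber at our point consists of the linear
forms which vanish on $u(0)$.

Let $a$ be the order of vanishing of $F$ along $T$. We first show that
$a$ is almost as large as $m$. The derivatives of $F$ of order $a$ in
the first variable form a section of
$p_1^*(S^a\Omega^1_X\otimes A)\otimes p_2^*A$ on $T'$. This section is
nonzero, because near a general point $T$ is a graph over the second
variable. If $a\leq m$, it vanishes to order at least $m-a$ along $R'$,
since these derivatives lie in $I^{m-a}$. Take its norm with respect to
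$p_1:T'\arrow X$, which has degree $d$, say. The norm is defined outside
the finite set over which $p_1$ is not finite, and it extends across
that set. We obtain a nonzero section of
$$S^{ad}\Omega^1_X\otimes O(B-(m-a)R),\qquad B=dA+p_{1*}p_2^*A.$$
Hence $(m-a)\,\alpha\cdot R\leq\alpha\cdot B$. So there is an integer
$c'\geq 0$, independent of $F$ and $m$, such that $a\geq m-c'$.

Now choose a vector $u'$ independent of $u(0)$, and expand
$$F(y(\tau)+su(\tau)+tu',\,y(\tau))=\sum_qf_q(\tau,s)\,t^q.$$
The left side vanishes to order at least $m$ along $s=t=0$, and to order
at least $a$ along $s=\tau^{\mu}$, $t=0$. So for $q\leq\min(m,a)$, the
function $f_q$ is divisible by $s^{m-q}(s-\tau^{\mu})^{a-q}$. It follows
that the coefficient of $s^{m-q}t^q$ in $F_m(y(\tau);su(\tau)+tu')$ is
divisible by $\tau^{\mu(a-q)}$. Up to a nonzero factor, the value of
$\overline{F}$ is obtained by dividing this polynomial by $\tau^{ej}$
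and setting $\tau=0$. Put $c=c'+ej_0$. For $q<m-c$ we have
$\mu(a-q)>ej$, and so $s^{m-q}t^q$ does not occur in $\overline{F}$.
Thus $\overline{F}$ is divisible by $t^{m-c}$. Since $t$ spans
$\Lambda$, the claim holds in this case.

\smallskip
{\it Case 2: $R$ is the image of a compact irreducible curve
$E\subset\X$.} Let $R'$ be the normalization of $R$, and let $\Lambda$
be the subbundle which agrees with the conormal bundle at the smooth
points of $R$. Choose coordinates $(z,w)$ on $\X$, centered at a general
point of $E$, with $E=\{z=0\}$. Consider the power series
$F((z_1,s),(z_2,0))$. It lies in the ideal $(z_1-z_2,s)^m$. So for
$q\leq m$, its part of degree $q$ in $s$ and of total degree $m+j$ has
the form
$$s^q(z_1-z_2)^{m-q}\,g_q(z_1,z_2),$$
with $g_q$ homogeneous of degree $j$. The value of $\overline{F}$ at the
origin is $\sum_qg_q(1,1)\,dz^{m-q}dw^q$. So it suffices to bound $q$
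whenever $g_q\neq 0$.

If $g_q\neq 0$, the displayed polynomial is not divisible by
$z_1^{j+1}$. So our power series contains a monomial $z_1^az_2^bs^q$
with $a\leq j$ and $a+b+q=m+j$. The coefficient of $z_2^b$ in
$F(x,(z_2,0))$, as a function of $x$, is a holomorphic section of $A$ on
all of $\X$. Its order of vanishing $a'$ along $E$ is at most $a$, and
it induces a nonzero section of $A(-a'E)$ on $E$. Every monomial in our
power series has total degree at least $m$. So this section on $E$
vanishes at the origin to order at least $m-a'-b\geq q-j$. Since $E$ is
compact,
$$q-j\leq A\cdot E-a'E^2.$$
Therefore $q\leq c$, where $c=j_0+A\cdot E+j_0|E^2|$. That is,
$\overline{F}$ is divisible by $dz^{m-c}$, as claimed.
\end{proof}

\section{Restriction to curves}
\label{curves}

We now turn to the case where the junction curves are numerically
negligible. Recall that the volume of a divisor $D$ on the threefold $P$
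is $\vol(D)=\limsup_l6h^0(P,lD)/l^3$. It extends to a continuous
function on $N^1(P)_{\R}$, which is homogeneous of degree 3 and positive
exactly on the big cone \cite[section 2.2]{Lazarsfeld}.

\begin{theorem}
\label{lower}
Let $X$ be a minimal surface of general type with generically large
fundamental group. Let $\alpha\in N^1(X)_{\R}$ be a nonzero nef class
such that $\alpha\cdot R=0$ for every junction curve $R$. Then, for
every integer $m\geq 1$ and every real number $t>0$,
$$\int_0^m\vol(s\xi+4A+t\alpha)\,ds\geq t\,m^3\,K\cdot\alpha.$$
\end{theorem}

We need the following well-known positivity property.

\begin{lemma}
\label{generic}
Let $X$ be a minimal surface of general type with an ample divisor $H$.
For a suitable large $N$, the restriction of $\Omega^1_X$ to a general
curve in $|NH|$ is ample.
\end{lemma}

\begin{proof}
Let $Q$ be a torsion-free quotient of $\Omega^1_X$ of rank 1. By
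Miyaoka's generic semipositivity theorem \cite{Miyaoka}, $c_1(Q)$ is
nonnegative on the ample cone. So if $c_1(Q)\cdot H=0$, then $c_1(Q)$ is
numerically trivial. The kernel of $\Omega^1_X\arrow Q$ would then be a
big line bundle, but Bogomolov showed that $\Omega^1_X$ contains none
\cite{Bogomolovtensor}. Since also $K\cdot H>0$, all Harder-Narasimhan
slopes of $\Omega^1_X$ with respect to $H$ are positive. By
Mehta-Ramanathan \cite{MR}, this remains true on a general curve in
$|NH|$. On a curve, that condition is equivalent to ampleness
\cite[Theorem 6.4.15]{Lazarsfeld}.
\end{proof}

\begin{proof} (Theorem \ref{lower})
Fix $m$. Let $\psi=\log B_{V^{m+1}}$, and let $\ida\subset O_Z$ be the
base ideal of $V^{m+1}$. By section \ref{setup}, $\psi$ is bounded
above, and bounded below outside a compact set. So the zero set of
$\ida$ is compact. It has $\Delta$ as an irreducible component, by Lemma
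\ref{types}. Let $\idb=\cup_n(\ida:I^n)$. The zero set of $\idb$ is the
union of the other components, and
$$I^n\idb\subset\ida$$
for some $n\geq m$. Outside a finite subset of $X$, the ideal
$\idb\cdot O_{\Delta}$ is equal to $O_X(-J)$, for an effective divisor
$J$ whose components are junction curves. Thus $\alpha\cdot J=0$,
whereas $\alpha\cdot A>0$.

Let $C\subset X$ be a smooth very ample curve which avoids that finite
set and is not contained in $J$, such that $\Omega^1_X|_C$ is ample and
$J\cdot C\leq A\cdot C$. By Lemma \ref{generic}, the rays spanned by
such curves in $N^1(X)_{\R}$ come arbitrarily close to the ray of
$\alpha$. Let $Z_C=p_2^{-1}(C)$, a covering of $X\times C$. The curve
$\Delta_C=\Delta\cap Z_C$ is isomorphic to $C$, and its ideal $I_C$ in
$Z_C$ satisfies $I_C/I_C^2=\Omega^1_X|_C$.

Let $l$ be an integer which is sufficiently large, depending on $C$. For
$i\geq 0$, put
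$$L_i=A^{2l}\boxtimes A^{2l}(iC),$$
and let $\rho_i$ be the rank of the map
$H(Z,L_i)\arrow H^0(Z,L_i\otimes O_Z/I^{lm})$. We will show that
\begin{equation}
\label{step}
\rho_i-\rho_{i-1}\geq\frac{(lm)^3-lm}{6}\,K\cdot C
\qquad\text{for all }i\geq 1.
\end{equation}

The equation of $C$ in the second variable is not a zero divisor on
$O_Z/I^{lm}$. Multiplying by it embeds the image for $L_{i-1}$ in the
image for $L_i$, as a subspace which restricts to zero on $Z_C$. Also,
$H(Z,L_i)$ maps onto $H(Z_C,L_i)$ by Lemma \ref{l2}(5). So
$\rho_i-\rho_{i-1}$ is at least the rank of
\begin{equation}
\label{restrict}
H(Z_C,L_i)\arrow H^0(Z_C,L_i\otimes O/I_C^{lm}),
\end{equation}
where $O$ is the structure sheaf of $Z_C$.

Let $\J\subset O$ be the multiplier ideal of $l\psi|_{Z_C}$. We have
$$\ida^l\cdot O\subset\J\subset I_C^{lm}.$$
The first inclusion holds because $|F|^2\leq\|F\|^2e^{\psi}$ for
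$F\in V^{m+1}$. For the second,
$\psi\leq(m+1)\log\dist(\cdot,\Delta_C)^2+O(1)$ near $\Delta_C$, which
has codimension 2 in $Z_C$, and so $\J\subset I_C^{l(m+1)-1}$. Give
$O_X(C)$ a metric of positive curvature. Then
$\Theta_{L_i}+i\partial\dbar(l\psi)\geq l(p_1^*\omega+p_2^*\omega)$.
Since $l$ is large, Lemma \ref{l2}(3) shows that $H(Z_C,L_i)$ maps onto
$H^0(Z_C,L_i\otimes O/\J)$ for all $i$.

We construct sections of $L_i\otimes O/\J$ which are supported on
$\Delta_C$. For each point $p\in C\cap J$, choose a germ $h_p$ of $\idb$
at $p$ whose restriction to $\Delta_C$ generates $O_C(-J)$. It is not a
zero divisor modulo any power of $I_C$. Let $\E\subset O/I_C^{ln}$ be
the invertible ideal which is generated by $h_p^l$ at each such point
$p$, and by 1 at all other points of $\Delta_C$. There is a homomorphism
of sheaves
$$\E\arrow O/\J$$
which sends the class of $h_p^lg$ to the class of $h_p^lg$ near $p$, and
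is the natural projection elsewhere on $\Delta_C$. Indeed, if
$h_p^lg\in I_C^{ln}$, then $g\in I_C^{ln}$, and so
$h_p^lg\in\ida^l\cdot O\subset\J$. At the other points of $\Delta_C$,
the ideal $\idb$ is trivial, and so $I_C^{ln}\subset\J$. Finally, $h_p^l$
lies in $\J$ at the points near $p$ outside $\Delta_C$, so that these
local maps extend by zero off $\Delta_C$.

The composite $\E\arrow O/\J\arrow O/I_C^{lm}$ has kernel $I_C^{lm}\E$.
So the rank of (\ref{restrict}) is at least the rank of
\begin{equation}
\label{thick}
H^0(L_i\otimes\E)\arrow H^0(L_i\otimes\E/I_C^{lm}\E).
\end{equation}
The $I_C$-adic filtration of $L_i\otimes\E$ has the graded pieces
$$S^j(\Omega^1_X|_C)\otimes O_C(4lA+iC-lJ),\qquad 0\leq j<ln.$$
The first factor is nef, of degree $j(j+1)K\cdot C/2$. The second has
degree at least $3lA\cdot C$, which exceeds twice the genus of $C$ for
$l$ large. So each graded piece has $H^1=0$ and
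$h^0\geq j(j+1)K\cdot C/2$. It follows that (\ref{thick}) is surjective,
and that its target has dimension at least
$$\sum_{j<lm}\frac{j(j+1)}{2}\,K\cdot C=\frac{(lm)^3-lm}{6}\,K\cdot C.$$
This proves (\ref{step}).

Now let $\lambda>0$, and take $i=\lfloor\lambda l\rfloor$. Summing
(\ref{step}), and filtering $O_Z/I^{lm}$ by powers of $I$, we get
$$i\,\frac{(lm)^3-lm}{6}\,K\cdot C\leq\rho_i\leq
\sum_{j<lm}h^0(P,j\xi+4lA+iC).$$
For the divisors $D$ on the right, $h^0(P,D)\leq\vol(D)/6+o(l^3)$,
uniformly in $j$. (To see this, choose finitely many $\Q$-divisors $D_0$
such that each $D/l$ differs from some $D_0$ by a small ample class
$D_0-D/l$, kept away from the boundary of the ample cone. Then use the
continuity of the volume.) Dividing by $l^4$ and letting $l$ go to
infinity gives
$$\lambda\,m^3\,K\cdot C\leq\int_0^m\vol(s\xi+4A+\lambda C)\,ds.$$
We can choose $C$ and $\lambda$ to make $\lambda C$ arbitrarily close to
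$t\alpha$. The theorem follows by continuity.
\end{proof}

\section{Surfaces of general type}

We need some results of Boucksom, Favre, and Jonsson \cite[Theorems A
and B, section 2]{BFJ}. The volume is a $C^1$ function on the big cone
of $P$. Its derivative at $L$ is written $3\langle L^2\rangle$. Thus
$\langle L^2\rangle$ is a linear form on $N^1(P)_{\R}$ which is
nonnegative on effective classes and satisfies
$\langle L^2\rangle\cdot L=\vol(L)$. Its value on a nef class does not
decrease when a pseudoeffective class is added to $L$. For a big
$\Q$-divisor $L$ and a prime divisor $D$, the number
$\langle L^2\rangle\cdot D$ is the restricted volume
$$\limsup_l\ \frac{2}{l^2}\,\text{rank}\big(H^0(P,lL)\arrow
H^0(D,lL)\big).$$

\begin{proof} (Theorem \ref{big})
The group $\pi_1X$ is infinite, since it is not virtually nilpotent.

Suppose first that $\pi_1X$ is not generically large. The Shafarevich
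map of Campana and Koll\'ar \cite{Campana, Kollar} is an almost
holomorphic fibration of $X$. The fundamental group of its very general
fiber has finite image in $\pi_1X$, and it contracts every curve through
a very general point whose normalization has that property. In our case
its base is therefore a curve $B$, and the map is a morphism
$X\arrow B$. So $\pi_1X$ is an extension of the orbifold fundamental
group of $B$ by a finite group. The orbifold must be hyperbolic, as
otherwise $\pi_1X$ would be virtually nilpotent. Bigness of $\Omega^1_X$
can be checked on a finite \'etale covering. So we can assume that there
is a fibration $f:X\arrow B$ with $B$ of genus at least 2.

Now Sakai's criterion \cite{Sakai} applies; here is the argument. On a
general fiber $F$, the bundle $\Omega^1_X|_F$ is an extension of the
ample line bundle $K_F$ by $O_F$. So $\xi$ is nef and big on
$\pi^{-1}(F)$, and hence $\xi+af^*K_B$ is big for $a$ large. Since
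$\xi-f^*K_B$ is effective, $(a+1)\xi$ is big.

\smallskip
From now on, suppose that $\pi_1X$ is generically large and that $\xi$
is not big. We have to show that $\xi$ is nef. It then follows that
$c_1^2(X)-c_2(X)=\xi^3=\vol(\xi)=0$.

By section \ref{setup}, $\xi$ is pseudoeffective. It is also ample on
the fibers of $\pi$. So $\xi+\theta$ is big for every ample class
$\theta$ on $X$. Define $\beta\in N^1(X)_{\R}$ by
$$\beta\cdot B=\lim_{\epsilon\arrow 0^+}
\langle(\xi+\epsilon A)^2\rangle\cdot B.$$
The limit exists for nef classes $B$ on $X$ by monotonicity, and hence
for all $B$. We have
$$\langle(\xi+\epsilon A)^2\rangle\cdot\xi=\vol(\xi+\epsilon A)
-\epsilon\langle(\xi+\epsilon A)^2\rangle\cdot A,$$
which tends to zero with $\epsilon$. So $\beta\cdot B\geq 0$ whenever
$m\xi+B$ is effective. That is, $\beta$ is a supporting class. Next, let
$\theta$ be an ample class on $X$, and choose $a$ with $aA-\theta$
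ample. As $\epsilon$ goes to zero,
\begin{equation}
\label{upper}
\vol(\xi+\epsilon\theta)=3\int_0^{\epsilon}
\langle(\xi+s\theta)^2\rangle\cdot\theta\,ds
\leq 3\epsilon\langle(\xi+a\epsilon A)^2\rangle\cdot\theta
=(3\beta\cdot\theta+o(1))\,\epsilon.
\end{equation}

Let $\alpha$ be any nonzero supporting class. By Theorem \ref{junction},
$\alpha\cdot R=0$ for every junction curve $R$, and so Theorem
\ref{lower} applies to $\alpha$. For $\theta=4A+t\alpha$, inequality
(\ref{upper}) says that $\vol(s\xi+\theta)\leq(3\beta\cdot\theta+o(1))s^2$
as $s$ goes to infinity. Letting $m$ go to infinity in Theorem
\ref{lower}, we find that $\beta\cdot(4A+t\alpha)\geq tK\cdot\alpha$.
This holds for all $t>0$, and so
\begin{equation}
\label{key}
\beta\cdot\alpha\geq K\cdot\alpha>0.
\end{equation}
The last inequality holds because $K$ is big and $\alpha$ is nef and
nonzero.

Nonzero supporting classes exist. Indeed, $\xi$ is on the boundary of
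the pseudoeffective cone of $P$. So some nonzero linear form on
$N^1(P)_{\R}$ is nonnegative on that cone and zero on $\xi$. Its
restriction to $N^1(X)_{\R}$ is nonzero, and is given by intersection
with a supporting class. By (\ref{key}), it follows that $\beta\neq 0$.
We can therefore take $\alpha=\beta$ in (\ref{key}), which gives
$\beta^2\geq K\cdot\beta>0$.

Let $C$ be a curve as in Lemma \ref{generic}, and put $P_C=\pi^{-1}(C)$.
The class $\xi$ is ample on $P_C$. So for rational $\epsilon>0$, the
restricted volume of $\xi+\epsilon A$ along $P_C$ is at most
$$(\xi+\epsilon A)^2\cdot P_C=K\cdot C+2\epsilon A\cdot C.$$
Hence $\beta\cdot C\leq K\cdot C$. Since the class of $C$ can be taken
on any rational ray in the ample cone, $K-\beta$ is nonnegative on all
nef classes, in particular on $\beta$ and on $K$. Together with
$\beta^2\geq K\cdot\beta$, this gives
$$\beta\cdot(K-\beta)=0,\qquad (K-\beta)^2=K\cdot(K-\beta)\geq 0.$$
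Since $\beta^2>0$, the Hodge index theorem implies that $\beta=K$.

Finally, suppose that $\xi\cdot\sigma<0$ for an irreducible curve
$\sigma\subset P$. Then $\sigma$ is not a fiber of $\pi$, and so it
meets $P_C$ at some point $p$. Choose an ample divisor $H$ on $P$ such
that $TP\otimes O(H)$ is globally generated. Suppose that a nonzero
section of a line bundle $D$ vanishes to order $\mu$ at the general
point of $\sigma$. Its derivatives of order $\mu$ give a nonzero section
of $S^{\mu}\Omega^1_P\otimes D$ on $\sigma$, and so
$(D+\mu H)\cdot\sigma\geq 0$. Thus there is a $\delta>0$ such that, for
all small rational $\epsilon>0$, every section of $l(\xi+\epsilon A)$
vanishes to order at least $\delta l$ along $\sigma$, and hence at $p$.

Let $E$ be the exceptional curve of the blow-up of $P_C$ at $p$. After
decreasing $\delta$, we can assume that $\xi-\delta E$ is ample on that
blow-up. Then the restricted volume of $\xi+\epsilon A$ along $P_C$ is
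at most
$$(\xi+\epsilon A-\delta E)^2=K\cdot C+2\epsilon A\cdot C-\delta^2.$$
So $\beta\cdot C\leq K\cdot C-\delta^2$, which contradicts $\beta=K$.
Therefore $\xi$ is nef.
\end{proof}

\section{Arbitrary K\"ahler surfaces}

\begin{proof} (Theorem \ref{main})
The fundamental group and the spaces of symmetric differentials are
bimeromorphic invariants, and so we can assume that $X$ is minimal. If
a finite \'etale covering of $X$ has positive first Betti number, then
it carries a nonzero holomorphic 1-form. As in \cite{BKT}, the norm of
that form is a nonzero symmetric differential on $X$. This covers the
case where $\pi_1X$ is virtually nilpotent, because an infinite finitely
generated nilpotent group maps onto $\Z$.

Suppose that $X$ is not of general type. We can assume that $b_1(X)=0$,
so that $\chi(X,O_X)>0$. Rational surfaces, K3 surfaces, and Enriques
surfaces have finite fundamental group. So by the Enriques-Kodaira
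classification, $X$ is an elliptic surface with positive Euler
characteristic. Then $\pi_1X$ is isomorphic to the orbifold fundamental
group of the base curve \cite[Theorem II.2.3]{FM}. Being infinite, it
has a subgroup of finite index which is the fundamental group of a curve
of positive genus. So the first paragraph applies.

It remains to consider a surface of general type whose fundamental group
is not virtually nilpotent. By Theorem \ref{big}, either $\Omega^1_X$ is
big, in which case $X$ has nonzero symmetric differentials, or
$\Omega^1_X$ is nef and $c_1^2(X)=c_2(X)$.
\end{proof}

\end{document}
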